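\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\vect}{\operatorname{vect}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OA}{\mathbb{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title[An obstruction to cluster tilting]{An obstruction to cluster tilting in \\ generalized higher cluster categories}
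\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, in characteristic zero, the existence of a cluster
tilting object in the higher cluster category of a $\nu_d$-finite
algebra forces certain twisted Hochschild homology groups of the
algebra to vanish. It follows that, for every $d\geq 2$, the bound on
the global dimension in the existence theorem of Amiot and Guo cannot
be dropped. Our results also disprove, in every dimension $d\geq 2$,
the conjecture of Herschend, Iyama, Minamoto and Oppermann that Fano
Geigle--Lenzing complete intersections are $d$-Cohen--Macaulay
finite. The proof uses reduction modulo $p$ and the Frobenius map of
topological Hochschild homology.
\end{abstract}

\maketitle

\section{Introduction}

Cluster tilting objects are the link between triangulated categories
and cluster algebras, and they are also the foundation of higher
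Auslander--Reiten theory. The basic examples lie in the cluster
categories of hereditary algebras \cite{BMRRT}, which are orbit
categories of derived categories \cite{Ke}. More generally, let $A$
be a finite-dimensional algebra of finite global dimension, let
$d\geq 2$, and put
\[
\Theta_d=\RHom_A(DA,A)[d].
\]
Tensoring with $\Theta_d$ is inverse to the shifted Serre functor
$\nu_d=\nu[-d]$. The higher cluster category $\C_d(A)$ is the
triangulated hull of the orbit category of $\per A$ under $\nu_d$. We
use Iyama's numbering, so $\C_d(A)$ is the category $\C_A^{(d-1)}$ of
\cite{Guo}, and our $d$-cluster tilting objects are called
$(d-1)$-cluster tilting there.

Amiot \cite{Am} for $d=2$ and Guo \cite{Guo} for all $d$ constructed
a $d$-cluster tilting object in $\C_d(A)$, see also \cite{Iy}. They
assume that
\begin{itemize}
\item[1)] $A$ has global dimension at most $d$;
\item[2)] $A$ is \emph{$\nu_d$-finite}: some tensor power of
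$\Theta_d$ has homology only in strictly negative cohomological
degrees.
\end{itemize}
Given 1), condition 2) says that $\Tor_d^A(-,DA)$ is nilpotent.
Condition 2) is a derived invariant, and on its own it makes
$\C_d(A)$ Hom-finite and $d$-Calabi--Yau. So one may ask whether it
is also enough for the existence of a cluster tilting object. The
structure theorems of Keller--Liu \cite{KL} and Tomonaga \cite{To} do
not decide this, since they start from a given cluster tilting
object. A special case of the question is part of a conjecture of
Herschend, Iyama, Minamoto and Oppermann \cite{HIMO}: a
Geigle--Lenzing complete intersection should be $d$-Cohen--Macaulay
finite exactly when it is Fano. For $d=1$ this is the classical
description of the domestic weighted projective lines.

In this article we answer the question negatively by means of a
general obstruction. \emph{If $A$ is $\nu_d$-finite and $\C_d(A)$ has
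a $d$-cluster tilting object, then}
\begin{equation}\label{eq:main}
\HH_i(A,\Theta_d^{\otimes j})=0\qquad\text{for all } i<0 \text{ and } j\geq 1 .
\end{equation}
The case $j=1$ says that $\HH^i(A)=0$ for $i>d$. The vanishing
\eqref{eq:main} is obvious when $A$ is derived equivalent to an
algebra satisfying 1). The content of the theorem is that it follows
from an arbitrary cluster tilting object. The graded endomorphism
algebra of such an object may have components of negative weight, and
we must show that they contribute nothing to Hochschild homology.

We do this in section 2. After reduction modulo a large prime $p$,
the Frobenius shows that homology in a negative weight $w$ forces
homology in weight $pw$, while smoothness bounds the weights from
below independently of $p$. The method is adapted from Mathew's proof
\cite{Ma} of Kaledin's degeneration theorem \cite{Ka}. The comparison
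of a bimodule with its cyclic tensor power is in the spirit of
Lipshitz--Treumann \cite{LT}. Earlier obstructions, for
Cohen--Macaulay modules and by other methods, can be found in
\cite{BIKR}, \cite{Dao} and \cite{SV}.

In section 3 we prove \eqref{eq:main} and give two families for which
it is the only obstruction. For instance, the incidence algebra of
the Boolean lattice of rank $n$ is $\nu_d$-finite if and only if
$n<3d$, and in this range its cluster category has a $d$-cluster
tilting object if and only if $n\leq 2d$. We do not know whether
\eqref{eq:main} is sufficient in general.

The last section treats Geigle--Lenzing hypersurfaces. For every
$d\geq2$, the one with weights $(d+1,d+2,\ldots,d+2)$ is Fano, but it
is neither $d$-Cohen--Macaulay finite nor $d$-vector bundle finite.
We also obtain a vanishing theorem of Bott type for projective
varieties with a cluster tilting subcategory of vector bundles.

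\section{Vanishing of Hochschild homology in negative weights}

Throughout, $k$ is an algebraically closed field of characteristic
zero, $D=\Hom_k(-,k)$ and $d\geq 2$. All tensor products are derived.
A \emph{graded} dg algebra or module carries a second $\Z$-grading,
by \emph{weight}, which the differential preserves. We write $M_w$
for the component of weight $w$ and put $M(1)_w=M_{w+1}$. Bounds on
degrees and weights always refer to homology, and \emph{connective}
means concentrated in cohomological degrees $\leq0$. The Hochschild
complex is $\HH(B,M)=M\otimes_{B^e}B$, and $\HH_i$ is its homology in
cohomological degree $-i$. A graded dg module over a connective $B$
has \emph{projective dimension at most $\ell$} if it lies in
$\mathcal P*\mathcal P[1]*\cdots*\mathcal P[\ell]$, where
$\mathcal P=\add\{B(j)\mid j\in\Z\}$.

Let $E$ be a graded dg $k$-algebra and $\Gamma=\tau_{\leq0}E$. We
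consider the following properties $(\star)$:
\begin{itemize}
\item[a)] $H^iE=0$ for $0<i<d$;
\item[b)] each simple graded $H^0E$-module $S$ is one-dimensional,
has projective dimension at most $d+1$ over $\Gamma$, and satisfies
$S\otimes_\Gamma E=0$;
\item[c)] $E\simeq E_\oo\otimes_\oo k$ for a finitely generated
subring $\oo\subset k$ and a graded dg $\oo$-algebra $E_\oo$ whose
weight components are perfect over $\oo$, and there is $c\geq0$ such
that $H^i(E_\oo)_w=0$ if $i>0$ and $w>c$, or if $i\leq 0$ and $w<-c$.
\end{itemize}

\begin{thm}\label{thm:main}
Suppose that $E$ has the properties $(\star)$, and let $w<0$.
\begin{itemize}
\item[1)] The complex $\HH(\Gamma)_w$ is acyclic.
\item[2)] We have $\HH_i(E)_w=0$ for all $i\geq2$.
\end{itemize}
\end{thm}

We shall use the following form of Nakayama's lemma. Let $H$ be a
graded algebra over a field, with finite-dimensional components and
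weights $\geq -c$. The ideal $I$ generated by the components of
weight $>2c$ has finite codimension and only positive weights. Hence
$MI\neq M$ for every nonzero graded module $M$ with weights bounded
below. It follows that such a module has a simple quotient, and that
$I$ annihilates all simple graded modules.

\begin{lem}\label{lem:smooth}
Let $B$ be a connective graded dg algebra over a field, with weights
bounded below and finite-dimensional total homology in each weight.
Assume that the simple graded $H^0B$-modules are one-dimensional and
perfect over $B$. Let $S$ be the sum of those of weight $0$. Then the
graded bimodule $B$ is a finite iterated extension of direct summands
of bimodules $B^e(-s)[i]$ with $\Tor_i^B(S,S)_s\neq0$.
\end{lem}

\begin{proof}
The simple graded $H^0(B^e)$-modules are the twists of the simple
summands of $S^e$. Put $M_0=B$. Suppose that $M_i$ is connective with
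weights bounded below, and that
\[
\Tor_n^{B^e}(M_i,S^e)\simeq\Tor^B_{n+i}(S,S)\qquad(n\geq0).
\]
The top of $H^0M_i$ is then the finite-dimensional space
$\Tor_i^B(S,S)$. Choose $P_i\in\add\{B^e(j)\}$ and a morphism
$P_i\to M_i$ that is bijective on tops. It is surjective on $H^0$ by
Nakayama's lemma, so its fibre $M_{i+1}$ satisfies the same
conditions with $i+1$ in place of $i$. For large $i$ we get
$M_i\otimes_{B^e}S^e=0$. Nakayama's lemma, applied to the highest
homology, gives $M_i=0$.
\end{proof}

\begin{lem}\label{lem:compare}
Under $(\star)$, the map $\HH_i(\Gamma)\to\HH_i(E)$ is surjective for
$i\geq 2$.
\end{lem}

\begin{proof}
Let $Q$ be the cone of $\Gamma\to E$. It lies in degrees $\geq d$ and
in weights $\leq c$. Since $H^0\Gamma$ has weights $\geq -c$, each
$H^iQ$ is a union of finite-dimensional graded submodules. Thus $Q$
belongs to the localizing subcategory generated by the simple
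modules, and b) gives $Q\otimes_\Gamma E=0$. Therefore
$E\otimes_\Gamma E\simeq E$ and $\HH(E)\simeq\HH(\Gamma,E)$.

By b) and lemma \ref{lem:smooth}, the complex $\HH(\Gamma,Q)$ is an
iterated extension of summands of twists of $Q[n]$ with
$0\leq n\leq d+1$. It therefore lies in cohomological degrees
$\geq-1$. The claim follows from the triangle
$\HH(\Gamma)\to\HH(\Gamma,E)\to\HH(\Gamma,Q)$.
\end{proof}

We now recall what we need about topological Hochschild homology. Let
$p$ be a prime.
\begin{itemize}
\item[(T1)] We have $\pi_*\THH(\F_p)=\F_p[\sigma]$ with $|\sigma|=2$,
and $\pi_i\THH(\Z_{(p)})=0$ for $0<i<2p-1$ \cite{Bo}. For an algebra
$B$ over a commutative ring $K$ we have
$\THH(B)\otimes_{\THH(K)}K\simeq\HH(B/K)$. In particular
$\THH(B)/\sigma\simeq\HH(B)$ for $K=\F_p$.
\item[(T2)] For a ring spectrum $B$ and a bimodule $M$, the cyclic
group $C_p$ acts on $\THH(B,M^{\otimes_Bp})$ by rotation. There is a
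Frobenius map to the Tate construction
\[
\varphi:\THH(B,M)\longrightarrow\THH(B,M^{\otimes_Bp})^{tC_p},
\]
natural in the pair $(B,M)$, which is the cyclotomic Frobenius for
$M=B$ \cite{LM}, \cite{KMN}.
\item[(T3)] For $B=M=\F_p$, the map $\varphi$ identifies its target
with $\THH(\F_p)[\sigma^{-1}]$ \cite[Corollary IV.4.13]{NS}.
\end{itemize}

\begin{prop}\label{prop:frob}
Let $\widetilde B$ be a connective graded dg $\Z_{(p)}$-algebra and
$B=\widetilde B\otimes_\Z\F_p$. Assume that $B$ has weights bounded
below, has finite-dimensional total homology in each weight, and is
perfect as a graded bimodule over $\F_p$. If
\[
\HH(B)_{pw}=0\qquad\text{and}\qquad \HH_i(B)_w=0\ \text{ for } i>2p-2,
\]
then $\HH(B)_w=0$.
\end{prop}

\begin{proof}
Step 1. \emph{The homotopy groups of $\THH(B)_w$ vanish in large
degrees.}

For a graded bimodule $M$, compose $\varphi$ with the inclusion of
weight $w$ and the projection onto weight $pw$. This gives a natural
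map
\[
\varphi_M:\THH(B,M)_w\longrightarrow\big(\THH(B,M^{\otimes_Bp})_{pw}\big)^{tC_p}.
\]
Both sides are exact in $M$. For the right hand side this is the
argument of \cite[Proposition III.1.1]{NS}: a triangle of bimodules
induces a finite filtration of the $p$-th power, whose intermediate
subquotients are induced from the trivial group and so have zero Tate
construction. Call $M$ \emph{good} if the fibre of $\varphi_M$ has no
homotopy in large degrees. The good bimodules form a thick
subcategory.

Let $V=B(a)$ and $M=B\otimes_{\F_p}V$. The morphism of pairs
$(\F_p,V)\to(B,M)$ given by $v\mapsto1\otimes v$ induces equivalences
\[
\THH(\F_p,V^{\otimes n})\simeq\THH(B,M^{\otimes_Bn})\qquad(n\geq1),
\]
since $M^{\otimes_Bn}=B\otimes_{\F_p}V^{\otimes n}$. So we may replace
$(B,M)$ by $(\F_p,V)$. As a graded complex, $V$ is a direct sum of
shifts and twists of $\F_p$. Only finitely many summands contribute
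to $V_w$ and to $(V^{\otimes p})_{pw}$. By exactness we may assume
that $V$ is a twist of $\F_p$. Then both sides vanish, or else the
map is the one in (T3), whose fibre lies in negative degrees. Thus
all $B^e(a)$ are good, and so $B$ is good.

The spectrum $\THH(B)_{pw}$ is connective, and $\sigma$ is invertible
on it because $\HH(B)_{pw}=0$. Hence it is zero. So the target of
$\varphi_B$ is zero, which proves step 1.

\smallskip
Step 2. \emph{For $i\leq 2p-2$ we have
$\pi_i\THH(B)_w\simeq\bigoplus_{n\geq0}\HH_{i-2n}(B)_w$.}

Here we follow \cite{Ma}. Put $\tau=\tau_{\leq2p-2}\THH(\F_p)$. We
have
\[
\THH(B)_w\simeq\THH(\widetilde B)_w\otimes_{\THH(\Z_{(p)})}\THH(\F_p).
\]
By connectivity, replacing the last factor by $\tau$ does not change
$\pi_i$ for $i\leq 2p-2$. By (T1), the ring map
$\THH(\Z_{(p)})\to\tau$ factors through $\Z_{(p)}$. The new tensor
product is therefore $\HH(\widetilde B/\Z_{(p)})_w\otimes_{\Z_{(p)}}\tau$.
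As a $\Z_{(p)}$-module, $\tau$ is the sum of the $\F_p[2n]$ with
$0\leq n<p$. This proves step 2.

\smallskip
Suppose now that $\HH(B)_w\neq0$. Then $\THH(B)_w\neq0$, and by step
1 it has a highest nonzero homotopy group, say $\pi_e$. The cofibre
sequence of $\sigma$ gives $\HH_{e+3}(B)_w\simeq\pi_e\neq0$. Hence
$e+3\leq 2p-2$, and step 2 shows that $\pi_{e+3}\THH(B)_w\neq 0$.
This contradicts the choice of $e$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
By lemma \ref{lem:compare}, it suffices to prove 1).

\smallskip
Step 1. \emph{Spreading out.}

After inverting an element, we may assume that $\oo$ is regular. Put
$\Gamma_\oo=\tau_{\leq0}E_\oo$, so that
$\Gamma_\oo\otimes_\oo k\simeq\Gamma$. This dg algebra is connective,
its weights are $\geq-c$, and its weight components are perfect over
$\oo$. The cone $Q_\oo$ of $\Gamma_\oo\to E_\oo$ has weights $\leq c$.
These properties are stable under base change. We shall enlarge $\oo$
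inside $k$ finitely many times, each time defining $\Gamma_\oo$,
$E_\oo$ and $Q_\oo$ by base change.

Let $S_1,\ldots,S_r$ be the simple modules of weight $0$. They are
perfect over $\Gamma$ and are killed by $-\otimes_\Gamma E$. After
enlarging $\oo$, there are therefore perfect graded
$\Gamma_\oo$-modules $K_a$ with
\[
K_a\otimes_\oo k\simeq S_a,\qquad K_a\otimes_{\Gamma_\oo}E_\oo=0 .
\]
The weights of $K_a$ are bounded below because those of $\Gamma_\oo$
are. They are bounded above because
$K_a[1]\simeq K_a\otimes_{\Gamma_\oo}Q_\oo$. Thus $K_a$ is perfect
over $\oo$. After localizing, its homology is free of rank one and
lies in degree $0$ and weight $0$.

The quotient of $H^0\Gamma_\oo$ by the ideal generated by the weights
$>2c$ is a finite $\oo$-module. Over $k$ it is an extension of $k^r$
by a nilpotent graded ideal. So we may assume that it is an extension
of $\oo^r$ by a nilpotent graded ideal. Finally, we may assume that
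$\oo$ is smooth over $\Z$.

\smallskip
Step 2. \emph{Bounds independent of the characteristic.}

Let $\kappa$ be the residue field of a maximal ideal of $\oo$, and
put $\Gamma_\kappa=\Gamma_\oo\otimes_\oo\kappa$. By step 1, the simple
graded $H^0\Gamma_\kappa$-modules are the twists of the perfect
modules $K_a\otimes_\oo\kappa$. Hence lemma \ref{lem:smooth} applies
to $\Gamma_\kappa$. The pairs $(i,s)$ occurring there lie in a finite
set $\Sigma$ that depends only on the $K_a$. For each $v$, the
complex $\HH(\Gamma_\kappa)_v$ is thus an iterated extension of
summands of the complexes
\[
(\Gamma_\oo)_{v-s}\otimes_\oo\kappa\,[i],\qquad(i,s)\in\Sigma .
\]
Consequently there is an integer $b$, independent of $\kappa$, such
that
\[
\HH(\Gamma_\kappa)_v=0\ \text{ for } v<-b,\qquad
\HH_i(\Gamma_\kappa)_w=0\ \text{ for } i>b .
\]

Step 3. \emph{Conclusion.}

Choose $\kappa$ of characteristic $p>b+2$. As $\oo$ is smooth over
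$\Z$, the map $\oo\to\kappa$ lifts to the Witt vectors $W(\kappa)$.
Put $\widetilde B=\Gamma_\oo\otimes_\oo W(\kappa)$, so that
$\widetilde B\otimes_\Z\F_p\simeq\Gamma_\kappa$. The extension
$\kappa/\F_p$ is finite and separable. So $\Gamma_\kappa$ is a
perfect bimodule over $\F_p$, and its Hochschild homology is the same
over both fields. Proposition \ref{prop:frob} now gives
$\HH(\Gamma_\kappa)_w=0$.

In each simplicial degree, the weight $w$ part of the cyclic bar
construction of $\Gamma_\oo$ is a finite sum of connective perfect
complexes. So $\HH(\Gamma_\oo/\oo)_w$ is connective with finitely
generated homology in each degree. Its base change to $\kappa$
vanishes, hence so does its localization at the corresponding maximal
ideal. Therefore $\HH(\Gamma)_w=0$.
\end{proof}

\section{Orbit categories of algebras of finite global dimension}

Let $A$ be a smooth and proper dg $k$-algebra, for example a
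finite-dimensional algebra of finite global dimension. Let $\Theta$
be an invertible dg bimodule. We write $\Theta^j$ for its tensor
powers and $Y(j)=Y\otimes_A\Theta^j$. The dg orbit construction of
\cite{Ke} yields a graded dg algebra
$\OA\simeq\bigoplus_{j\in\Z}\Theta^j$. The idempotent complete
triangulated hull of the orbit category is $\C=\per\OA$, and the
functor $\pi=-\otimes_A\OA$ satisfies
\[
\Hom_\C(\pi X,\pi Y)\simeq\bigoplus_{j\in\Z}\Hom_{\per A}(X,Y(j)).
\]
For $\Theta=\Theta_d$ we obtain $\C_d(A)$.

A functorially finite subcategory $\U$ of a triangulated category is
\emph{$d$-cluster tilting} if
\begin{align*}
\U&=\{Y\mid\Hom(\U,Y[i])=0\text{ for }0<i<d\}\\
&=\{Y\mid\Hom(Y,\U[i])=0\text{ for }0<i<d\}.
\end{align*}
An object $T$ is $d$-cluster tilting if $\add T$ is.

\begin{thm}\label{thm:orbit}
Let $A$ be a finite-dimensional $k$-algebra of finite global
dimension. Let $\Theta$ be an invertible bimodule complex such that
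$\Theta^N$ lies in degrees $\leq-1$ for some $N\geq1$. Then $\C$ is
$\Hom$-finite. Suppose that $\C$ has a $d$-cluster tilting object, or
that $\per A$ has a $d$-cluster tilting subcategory of the form
$\add\{T(j)\mid j\in\Z\}$. Then
\[
\HH_i(A,\Theta^j)=0\qquad\text{for all } i<0\text{ and } j\geq1 .
\]
\end{thm}

We need three lemmas. The first is a form of the gradability of rigid
objects, compare \cite{AO}.

\begin{lem}\label{lem:grade}
Suppose that $\C$ is $\Hom$-finite and that $X\in\C$ is $d$-cluster
tilting. Then $X\simeq\pi T$ for some $T\in\per A$, and
$\U=\add\{T(j)\mid j\in\Z\}$ is $d$-cluster tilting in $\per A$.
\end{lem}

\begin{proof}
The module $X'=X\otimes_A\OA$ is quasi-isomorphic to
$X\otimes_kk[t^{\pm1}]$, on which an element $a\in\OA_j$ acts as
$a\otimes t^j$. So there is a triangle
\[
X'\xrightarrow{\,t-1\,}X'\longrightarrow X\longrightarrow X'[1].
\]
The $k[t^{\pm1}]$-module $\Hom(X,X'[1])$ is finitely generated,
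because $X$ is perfect and each $H^iX$ is finite-dimensional. Since
$\Hom(X,X[1])=0$, the element $t-1$ acts surjectively on this module,
hence bijectively. Thus $X'\to X$ is a split epimorphism. By
compactness, $X$ is a summand of $\pi Y$ for some $Y\in\per A$.

If $Y$ is indecomposable, the endomorphism algebra of $\pi Y$ is
finite-dimensional and $\Z$-graded with local component of weight
zero. It is therefore local \cite{GG}. The Krull--Schmidt theorem now
gives $X\simeq\pi T$.

The formula for morphisms in $\C$ shows that $\U$ is functorially
finite and that $\Hom(\U,\U[i])=0$ for $0<i<d$. If $Y\in\per A$
satisfies one of the two orthogonality conditions, then $\pi Y$ lies
in $\add\pi T$. Restricting to $A$, we see that $Y$ is a summand of a
direct sum of twists of $T$. As $Y$ is compact, it lies in $\U$.
\end{proof}

The second lemma is a dg version of the resolutions of simple modules
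of Keller--Reiten \cite{KR}. It is closely related to the fundamental
domains of \cite{Am}, \cite{Guo} and \cite{To}.

\begin{lem}\label{lem:simple}
Let $T\in\per A$, and put $\U=\add\{T(j)\mid j\in\Z\}$,
$E=\bigoplus_j\RHom(T,T(j))$ and $\Gamma=\tau_{\leq0}E$. Let $Y_0$ be
an indecomposable summand of $T$ and $S$ the corresponding simple
graded module. Suppose that there are triangles
\[
Y_{i+1}\longrightarrow U_i\xrightarrow{\,f_i\,}Y_i\longrightarrow Y_{i+1}[1]
\qquad(0\leq i<d)
\]
such that $f_0$ is right almost split in $\U$, the other $f_i$ are
right $\U$-approximations, and $Y_d\in\U$. Then $S$ has projective
dimension at most $d+1$ over $\Gamma$, and $S\otimes_\Gamma E=0$.
\end{lem}

\begin{proof}
Put $F(Y)=\bigoplus_j\RHom(T,Y(j))$ and $G(Y)=\tau_{\leq0}F(Y)$. For
$Y\in\U$, the module $G(Y)$ lies in $\add\{\Gamma(j)\}$, and the
natural map $G(Y)\otimes_\Gamma E\to F(Y)$ is invertible. For
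$i\geq1$ the map $H^0F(f_i)$ is surjective, so $G$ takes the $i$-th
triangle to a triangle. By descending induction, $G(Y_1)$ has
projective dimension at most $d-1$, and
$G(Y_1)\otimes_\Gamma E\simeq F(Y_1)$. The cokernel of $H^0F(f_0)$ is
$S$, so there are triangles
\[
G(Y_1)\to G(U_0)\to N\to G(Y_1)[1],\qquad N\to G(Y_0)\to S\to N[1].
\]
They give the bound on the projective dimension. They also show that
$N\otimes_\Gamma E\to F(Y_0)$ is invertible, so $S\otimes_\Gamma E=0$.
\end{proof}

\begin{lem}\label{lem:weight}
For every $i$, the space $D\HH_{-i}(A,\Theta)$ is a direct summand of
$\HH_{i+1}(\OA)_{-1}$.
\end{lem}

\begin{proof}
Put $M=\OA_{-1}\simeq\Theta^{-1}$ and consider the maps of graded
bimodules
\[
\OA\otimes_AM\otimes_A\OA\longrightarrow\OA\otimes_A\OA\longrightarrow\OA ,
\]
given by $a\otimes m\otimes b\mapsto am\otimes b-a\otimes mb$ and by
multiplication. In weight $w$ this is $\Theta^w$ tensored with the
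short exact sequence $k[t^{\pm1}]\xrightarrow{t-1}k[t^{\pm1}]\to k$.
So it is a triangle. Apply $-\otimes_{\OA^e}\OA$ and take weight
$-1$. We find that $\HH(\OA)_{-1}$ is the cone of the endomorphism of
$\HH(A,M)$ induced by $m\mapsto m\cdot1-1\cdot m=0$. Hence
\[
\HH(\OA)_{-1}\simeq\HH(A,M)\oplus\HH(A,M)[1].
\]
Since $\RHom_{A^e}(A,A^e)$ is inverse to $DA$, we also have
\[
D\HH(A,\Theta)\simeq\RHom_{A^e}(\Theta,DA)\simeq
\RHom_{A^e}(A,DA\otimes_AM)\simeq\HH(A,M).\qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:orbit}]
There is a constant $C$ such that, for $j\geq0$, the complex
$\Theta^j$ lies in degrees $\leq C-j/N$. Then
$\Theta^{-j}=\RHom_A(\Theta^j,A)$ lies in degrees $\geq j/N-C$. So
each $H^i\OA$ is finite-dimensional, and $\C$ is Hom-finite.

By lemma \ref{lem:grade}, in both cases $\per A$ has a $d$-cluster
tilting subcategory $\U=\add\{T(j)\}$. Replacing $\Theta$ by
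$\Theta^j$ and $T$ by $T\oplus\cdots\oplus T(j-1)$ does not change
$\U$. So it is enough to treat $j=1$. We may assume that the
indecomposable summands of $T$ are pairwise non-isomorphic up to
twist. Let us check $(\star)$ for $E=\bigoplus_j\RHom(T,T(j))$.
Property a) is clear.

For c), choose $\oo$ over which $A$ has a smooth model that is free
of finite rank, $\Theta$ has an invertible model and $T$ has a
perfect model. After localizing, $\Theta_\oo^N$ lies in degrees
$\leq-1$. The two estimates above then hold over $\oo$. With a larger
constant they hold for
$(E_\oo)_j=T_\oo\otimes\Theta_\oo^j\otimes T_\oo^\vee$, which gives c).

For b), note that $H^0E$ is finite-dimensional. So no indecomposable
object of $\U$ is isomorphic to a nontrivial twist of itself, and the
simple graded modules are one-dimensional. For the same reason $\U$
has right almost split morphisms. Form triangles as in lemma
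\ref{lem:simple} by choosing approximations. Induction on $i$ gives
$\Hom(\U,Y_i[n])=0$ for $0<n<i\leq d$. Hence $Y_d\in\U$, and lemma
\ref{lem:simple} gives b).

The same approximation argument shows that $\U$ generates $\per A$.
So $E$ and $\OA$ are graded derived Morita equivalent, and
$\HH(E)\simeq\HH(\OA)$ as graded complexes. Theorem \ref{thm:main}
and lemma \ref{lem:weight} give $\HH_{-i}(A,\Theta)=0$ for $i\geq1$.
\end{proof}

\begin{cor}\label{cor:cluster}
Let $A$ be a nonzero finite-dimensional $k$-algebra of finite global
dimension $g$.
\begin{itemize}
\item[1)] If $A$ is $\nu_d$-finite and $\C_d(A)$ has a $d$-cluster
tilting object, then \eqref{eq:main} holds. In particular,
$\HH^i(A)=0$ for $i>d$.
\item[2)] If $A$ is $\nu_d$-finite and $\HH^g(A)\neq0$, then
$\C_d(A)$ has a $d$-cluster tilting object if and only if $g\leq d$.
\item[3)] If $\Theta_d^{-N}$ lies in degrees $\leq-1$ for some
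$N\geq1$, then $\C_d(A)$ is $\Hom$-finite and has no $d$-cluster
tilting object.
\end{itemize}
In 1) and 3), the cluster tilting object may be replaced by a
$d$-cluster tilting subcategory of $\per A$ of the form
$\add\{\nu_d^jT\mid j\in\Z\}$.
\end{cor}

\begin{proof}
Part 1) is theorem \ref{thm:orbit} for $\Theta=\Theta_d$, together
with the isomorphism $\HH_i(A,\Theta_d)\simeq\HH^{d-i}(A)$. Part 2)
follows from 1) and the existence theorem of Amiot and Guo
\cite[Section 4]{Guo}. For 3), apply theorem \ref{thm:orbit} to
$\Theta=\Theta_d^{-1}=DA[-d]$ and note that
$\HH_{-d}(A,\Theta)\simeq D\HH^0(A)\neq0$.
\end{proof}

\begin{example}
A canonical algebra of type $(2,2,2,2)$ has global dimension $2$ and
nonzero $\HH^2$ \cite{Ha}, and $\nu^2$ acts on its perfect complexes
as $[2]$. Let $A$ be its $n$-th tensor power. Then $A$ is
$\nu_d$-finite if and only if $d>n$. For these $d$, the category
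$\C_d(A)$ has a $d$-cluster tilting object if and only if $d\geq2n$.
\end{example}

The conditions with $j>1$ already matter for tensor products of path
algebras of type $A$. For $p\geq2$, let $B_p$ be the path algebra of
the linearly oriented quiver of type $A_{p-1}$.

\begin{prop}\label{prop:typeA}
Let $A=B_{p_1}\otimes\cdots\otimes B_{p_n}$ and $j\geq1$. Then
$\HH_i(A,\Theta_d^j)\neq0$ for
\[
i=\sum_{a=1}^n\Big(\Big\lfloor\frac j{p_a}\Big\rfloor+\Big\lceil\frac j{p_a}\Big\rceil\Big)-(n-d)j .
\]
If all the $p_a$ divide $j$, then $\Theta_d^j\simeq A[i]$.
\end{prop}

\begin{proof}
Let $B=B_p$ and $\theta=\RHom_B(DB,B)[1]$. This bimodule induces the
inverse Auslander--Reiten translation, and $\theta^p\simeq B[2]$ as
bimodules \cite{MY}. The bimodule $\Theta_d$ is the external tensor
product of the bimodules $\theta$ of the factors, shifted by $[d-n]$.
This gives the last claim. By the K\"unneth formula, it remains to
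show that $\HH_i(B,\theta^j)\neq0$ for
$i=\lfloor j/p\rfloor+\lceil j/p\rceil$. By periodicity we may assume
$0\leq j<p$, and the case $j=0$ is clear.

Let $0<j<p$. Tensoring with $\theta$ is right $t$-exact, so its
inverse is left $t$-exact. Moreover $\theta^{-1}=DB[-1]$. It follows
that $\theta^j\simeq\theta^{j-p}[2]$ lies in degrees $-1$ and $0$.
The bimodule $B$ has projective dimension at most $1$, so
$\HH_i(B,\theta^j)=0$ unless $0\leq i\leq2$.

For any perfect bimodule $M$, the Euler characteristic of $\HH(B,M)$
is the trace of $M$ on $K_0(\per B)$, as one checks on indecomposable
projective bimodules. The eigenvalues of $\theta$ on $K_0$ are those
of a Coxeter element, namely the nontrivial $p$-th roots of unity. So
the Euler characteristic of $\HH(B,\theta^j)$ is $-1$, and therefore
$\HH_1(B,\theta^j)\neq0$.
\end{proof}

\begin{thm}\label{thm:boolean}
Let $A=B_3^{\otimes n}$ be the incidence algebra of the Boolean
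lattice of rank $n$. Then $A$ is $\nu_d$-finite if and only if
$n<3d$, and $\C_d(A)$ is $\Hom$-finite if and only if $n\neq3d$. For
$n\neq 3d$, the category $\C_d(A)$ has a $d$-cluster tilting object
if and only if $n\leq2d$.
\end{thm}

\begin{proof}
Proposition \ref{prop:typeA} gives $\Theta_d^3\simeq A[3d-n]$, which
proves the first two statements. It also gives
$\HH_{2d-n}(A,\Theta_d^2)\neq0$. So corollary \ref{cor:cluster}
excludes both $2d<n<3d$ and $n>3d$. The algebra $B_3\otimes B_3$ is
derived equivalent to a path algebra of type $D_4$. Hence $A$ is
derived equivalent to an algebra of global dimension
$\lceil n/2\rceil$. If $n\leq2d$, the theorem of Amiot and Guo
applies to this algebra.
\end{proof}

Taking $n=2d+1$, we obtain for each $d\geq2$ a $\nu_d$-finite algebra
whose higher cluster category has no cluster tilting object.

\section{Cluster tilting for Geigle--Lenzing hypersurfaces}

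Let $n=d+2$ and $p_1,\ldots,p_n\geq2$. Following \cite{HIMO}, put
\[
R=k[X_1,\ldots,X_n]/(X_1^{p_1}+\cdots+X_n^{p_n}),\qquad
\LL=\langle\vec x_1,\ldots,\vec x_n,\vec c\mid p_a\vec x_a=\vec c\,\rangle .
\]
The ring $R$ is graded by the abelian group $\LL$, with $X_a$ in
degree $\vec x_a$. Let $\vec\omega=\vec c-\sum_a\vec x_a$. The pair
$(R,\LL)$ is \emph{Fano} if $\sum_a1/p_a>1$. It is
\emph{$d$-Cohen--Macaulay finite} if the category
$\mathrm{CM}^{\LL}R$ of graded maximal Cohen--Macaulay modules has a
$d$-cluster tilting subcategory with finitely many indecomposable
objects up to degree shift. We use the triangle equivalence
\[
\underline{\mathrm{CM}}^{\LL}R\simeq\per A,\qquad A=B_{p_1}\otimes\cdots\otimes B_{p_n},
\]
and the fact that the Serre functor of the left hand side is
$(\vec\omega)[d]$, see \cite{FU} and \cite{HIMO}.

\begin{thm}\label{thm:GL}
Suppose that $\sum_a1/p_a\neq1$ and that $(R,\LL)$ is
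$d$-Cohen--Macaulay finite. Then $(R,\LL)$ is Fano and
\begin{equation}\label{eq:GL}
\sum_{a=1}^{d+2}\Big(\Big\lfloor\frac j{p_a}\Big\rfloor+\Big\lceil\frac j{p_a}\Big\rceil\Big)\geq2j
\qquad\text{for all } j\geq1 .
\end{equation}
In particular, for every $d\geq2$, the hypersurface with weights
$(d+1,d+2,\ldots,d+2)$ is Fano and is not $d$-Cohen--Macaulay finite.
\end{thm}

\begin{proof}
The given subcategory induces a $d$-cluster tilting subcategory $\U$
of the stable category. By Serre duality and the two orthogonality
conditions, $\U$ is stable under $\nu_d^{\pm1}=(\pm\vec\omega)$. The
group $\LL/\Z\vec\omega$ is finite, so $\U=\add\{\nu_d^jT\mid j\in\Z\}$
for some object $T$.

Let $l$ be the product of the $p_a$. Proposition \ref{prop:typeA}
gives $\Theta_d^l\simeq A[2l(\sum_a1/p_a-1)]$. Part 3) of corollary
\ref{cor:cluster} excludes $\sum_a1/p_a<1$. So $(R,\LL)$ is Fano and
$A$ is $\nu_d$-finite. Now \eqref{eq:GL} follows from part 1) of that
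corollary and proposition \ref{prop:typeA}.

For the weights in the last statement we have
$\frac1{d+1}+\frac{d+1}{d+2}>1$. For $j=d+1$, the inequality
\eqref{eq:GL} reads $d+3\geq2d+2$, which is false for $d\geq2$.
\end{proof}

\begin{example}
Suppose that all weights equal $p$. Then $(R,\LL)$ is Fano if and
only if $p\leq d+1$, whereas \eqref{eq:GL} for $j=p-1$ requires
$p\leq d/2+2$. So for large $d$, about half of the Fano Fermat
hypersurfaces are counterexamples to the conjecture.
\end{example}

We turn to vector bundles. Let $Y=\operatorname{Spec}R\setminus\{0\}$.
The \emph{Geigle--Lenzing projective space} of $(R,\LL)$ is the
quotient stack of $Y$ by the diagonalizable group with character
group $\LL$. It is smooth and proper of dimension $d$.

Let $X$ be such a space, or a smooth projective variety of dimension
$d$. A subcategory $\U$ of $\vect X$ is \emph{$d$-cluster tilting} if
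it is functorially finite, generating and cogenerating, and equals
both of its orthogonals in $\vect X$ with respect to
$\Ext^1,\ldots,\Ext^{d-1}$. A Geigle--Lenzing projective space is
\emph{$d$-vector bundle finite} if there is such a $\U$ with finitely
many indecomposable objects up to degree shift \cite{HIMO}. For a
line bundle $\mathcal L$, we write $\HH(X,\mathcal L)$ for the
Hochschild complex with coefficients in the functor
$-\otimes\mathcal L$.

\begin{thm}\label{thm:vect}
Let $\mathcal L$ be an ample line bundle on $X$. Suppose that
$\vect X$ has a $d$-cluster tilting subcategory
$\U=\add\{V\otimes\mathcal L^j\mid j\in\Z\}$, where the
indecomposable summands of $V$ are pairwise non-isomorphic up to
powers of $\mathcal L$. Then
$E=\bigoplus_j\RHom(V,V\otimes\mathcal L^j)$ has the properties
$(\star)$, and $\HH_i(X,\mathcal L^j)=0$ for $i<0<j$. If $X$ is a
variety, this means that
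\[
H^q(X,\Omega_X^p\otimes\mathcal L^j)=0\qquad\text{for all } q>p\text{ and } j\geq1 .
\]
\end{thm}

\begin{proof}
The perfect complexes on $X$ form the category $\per A$ for a smooth
and proper dg algebra $A$, so lemmas \ref{lem:simple} and
\ref{lem:weight} are available. Property a) is clear. For c), spread
out $X$, $\mathcal L$ and $V$ over a finitely generated ring. The
higher cohomology of $V^\vee\otimes V\otimes\mathcal L^j$ over this
ring vanishes for $j\gg0$ by Serre's theorem, and its sections vanish
for $j\ll0$.

The algebra $H^0E$ is finite over the section ring of $\mathcal L$.
So its simple graded modules are one-dimensional, and each
indecomposable $Y_0\in\U$ has a right almost split morphism $f_0$.
This morphism is surjective, because $Y_0$ is a quotient of a sum of
copies of $Y_0\otimes\mathcal L^{-N}$ for some $N>0$. Right
$\U$-approximations of vector bundles are surjective because $\U$ is
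generating. So all the objects $Y_i$ in lemma \ref{lem:simple} are
vector bundles. As before $\Ext^n(\U,Y_d)=0$ for $0<n<d$, so
$Y_d\in\U$ and b) holds. Likewise every vector bundle has a finite
$\U$-resolution, so $\U$ generates $\per A$.

Theorem \ref{thm:main} and lemma \ref{lem:weight} give the vanishing
for $j=1$. The general case follows on replacing $\mathcal L$ by
$\mathcal L^j$. The last statement is the
Hochschild--Kostant--Rosenberg decomposition.
\end{proof}

\begin{cor}
For every $d\geq2$, the Fano Geigle--Lenzing projective space $X$
with weights $(d+1,d+2,\ldots,d+2)$ is not $d$-vector bundle finite.
\end{cor}

\begin{proof}
Suppose that it is. By Serre duality, the cluster tilting subcategory
is stable under $(\pm\vec\omega)$. Put $\vec y=-(d+1)\vec\omega$ and
$\mathcal L=\mathcal O(\vec y)$. As $\LL/\Z\vec y$ is finite, theorem
\ref{thm:vect} applies. By theorem \ref{thm:main} we get
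$\HH_d(E)_{-1}=0$.

Let $G$ be the character group of $\LL/\Z\vec y$. The quotient stack
$[Y/G]$ is the $\mathbb G_m$-torsor over $X$ defined by $\mathcal L$.
The pull-back of $V$ generates its perfect complexes and has derived
endomorphism algebra $E$. By Baranovsky's theorem \cite{Ba},
\[
\HH_d(E)\simeq\Big(\bigoplus_{g\in G}\ \bigoplus_{p-q=d}H^q(Y^g,\Omega^p_{Y^g})\Big)^G ,
\]
and weight $-1$ corresponds to the $\LL$-degree $-\vec y$.

Let $g$ multiply $X_1$ by a primitive $(d+1)$-th root of unity and
fix the other variables. It is trivial on $\vec y$, so it belongs to
$G$. Its fixed locus is the punctured hypersurface $f=0$ of dimension
$d$, where $f=X_2^{d+2}+\cdots+X_n^{d+2}$. This carries the nonzero
$d$-form $dX_2\cdots dX_n/df$, of degree
\[
\vec x_2+\cdots+\vec x_n-\vec c=-\vec\omega-\vec x_1 .
\]
Since $(d+2)\vec\omega=\vec c-(d+2)\vec x_1=-\vec x_1$, this degree
equals $(d+1)\vec\omega=-\vec y$. So the form is $G$-invariant and
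gives a nonzero element of $\HH_d(E)_{-1}$, a contradiction.
\end{proof}

\end{document}
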